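\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator*{\avg}{avg}

\title{Smooth Densities for Nonlinear Bernoulli Convolutions\\
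and for Open Sets of Iterated Function Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H os proved that, for each $r$, almost every Bernoulli convolution
with parameter close to one has a $C^r$ density. We show that there are
no exceptional parameters when the drift is nonlinear. If $b$ is analytic
and non-affine, with bounded derivatives and $\sup b'<0$, then the
stationary measure of $x\mapsto x+hb(x)\pm\sqrt h$ has a $C^r$ density
for every sufficiently small $h$. This follows from a stability theorem:
a law on contractions of the line has a $C^r$ stationary density whenever
it is weakly close to a law with absolutely continuous jets. In
particular, there are open sets of finite iterated function systems with
$C^r$ densities. The proof combines anti-concentration of jets,
decoupling for the moment curve, and an escape argument across scales.
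An example shows that the stability theorem fails for affine maps.
\end{abstract}

\tableofcontents

\section{Introduction, main results and assumptions}

Let $f_1,f_2,\ldots$ be independent random contractions of $\R$ with
common law $\mu$. We study the regularity of the stationary measure
$\nu_\mu$ of the Markov chain
\begin{equation}\label{eq:chain}
X_n=f_n(X_{n-1}),\qquad \nu_\mu=\int f_*\nu_\mu\dd\mu(f).
\end{equation}
A finitely supported $\mu$ is an iterated function system with weights,
and $\nu_\mu$ is then its self-conformal measure. The basic example
consists of the two equally likely maps
\begin{equation}\label{eq:euler}
x\longmapsto x+hb(x)\pm\sqrt h,
\end{equation}
where $h>0$ is small and $b'<0$. This is the Euler scheme with coin-flip
increments for $\mathrm dY=b(Y)\dd t+\mathrm dW$. For $b(x)=-x$, the
stationary measure is a dilate of the Bernoulli convolution with
parameter $1-h$. For non-affine $b$ we call it a \emph{nonlinear
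Bernoulli convolution}.

Erd\H os showed that a Bernoulli convolution is singular when its
parameter is the reciprocal of a Pisot number in $(1,2)$ \cite{Erdos39}.
He also showed that, for each $r$, it has a $C^r$ density for almost
every parameter sufficiently close to one \cite{Erdos40}. Whether
``almost every'' can be replaced by ``every'' is a long-standing problem.
The results on typical parameters were strengthened by Solomyak
\cite{Solomyak} and Shmerkin \cite{Shmerkin}. Explicit absolutely
continuous examples at algebraic parameters were obtained by Varj\'u
\cite{Varju} and Kittle--Kogler \cite{KK1}, who recently also obtained
continuous densities \cite{KK2}. Singular examples outside the Pisot
class appear in \cite{OpenAI}.

The difficulty is the same for linear and nonlinear maps. When $\mu$ is
finitely supported, $X_n$ takes finitely many values, so one cannot
integrate by parts in the noise. The known proofs of high smoothness
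either average over a parameter, or use algebraic generators to obtain a
spectral gap \cite{Bourgain12,BQ,LV}. The first method leaves an
exceptional set, and the hypotheses of the second are destroyed by
perturbation. As far as we know, it has remained open whether the
conclusion of Erd\H os holds at every small $h$ for any drift in
\eqref{eq:euler}, and whether any open set of finite iterated function
systems on the line has $C^r$ densities for a prescribed large $r$.

We answer both questions. The first has a positive answer for every
non-affine analytic drift in a natural class
(Theorem~\ref{thm:bernoulli}), and the second for every $r$
(Theorem~\ref{thm:open}). Both follow from one stability theorem. It
concerns the space $\cM$ of laws on $C^m$ maps with
$\alpha\le f'\le\beta<1$, equipped with the weak topology; see
Assumption~\ref{ass:main}. We write $F_n=f_n\circ\cdots\circ f_1$ and
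$j^k_xF=(F(x),F'(x),\ldots,F^{(k)}(x))$.

\begin{definition}[Nondegenerate jets]\label{def:nondeg}
A law $\mu_0$ is \emph{nondegenerate to order $k$} if there is $t_0\ge1$
such that, under $\mu_0$, the vector $j^k_xF_{t_0}$ has a density on
$\R^{k+1}$ for every $x$, and this density depends continuously on $x$
in $L^1(\R^{k+1})$.
\end{definition}

Taking marginals shows that such a law is also nondegenerate to all lower
orders.

\begin{theorem}[Smoothness under weak perturbation of the noise]
\label{thm:main}
For $0<\alpha<\beta<1$ and an integer $r\ge0$ there is $m_0$ such that
the following holds under Assumption~\ref{ass:main}, for all $m\ge m_0$
and $A>1$. Every $\mu_0\in\cM$ that is nondegenerate to order $m-1$ has
an open neighborhood $\cU\subset\cM$ with properties \textup{(i)} and
\textup{(ii)}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Smoothness.} There is $C$ such that
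\begin{equation}\label{eq:decay}
|\widehat\nu_\mu(\xi)|\le C(1+|\xi|)^{-r-2}
\qquad(\mu\in\cU,\ \xi\in\R).
\end{equation}
In particular, $\nu_\mu$ has a density $\rho_\mu\in C_b^r(\R)$.
\item \emph{Stability.} The map $\mu\mapsto\rho_\mu$ is continuous from
$\cU$ to $C_b^r(\R)$.
\item \emph{Genericity.} The union of these neighborhoods is an open and
dense subset of $\cM$.
\end{enumerate}
\end{theorem}

Only $\mu_0$ is assumed nondegenerate. The laws in $\cU$ may be finitely
supported, and no separation or Diophantine condition is imposed on them.

\begin{theorem}[Nonlinear Bernoulli convolutions]\label{thm:bernoulli}
Let $b:\R\to\R$ be real analytic and non-affine. Suppose that
$\sup b'<0$ and that each derivative of $b$ of positive order is bounded.
Let $\varepsilon$ be a bounded random variable with mean zero and
variance one. For every $r$ there is $h_r>0$ such that, for
\emph{every} $h\in(0,h_r)$, the stationary measure of
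$x\mapsto x+hb(x)+\sqrt h\,\varepsilon$ has a density
$\rho_h\in C_b^r(\R)$. As $h\to0$, it converges in $C_b^r(\R)$ to the
probability density proportional to $\exp(2\int_0^xb)$.
\end{theorem}

For example, one may take $b(x)=-x+\frac12\sin x$ and $\varepsilon=\pm1$.

\begin{theorem}[Open sets of finite systems]\label{thm:open}
Let $g:\R\to\R$ be real analytic and non-affine. Suppose that
$0<\inf g'\le\sup g'<1$ and that each derivative of $g$ of positive order
is bounded. Let $I$ be a compact interval whose interior contains
$g(I)+[0,1]$. For every $r$ there are $m$ and $N_0$ such that, for every
$N\ge N_0$, the system
\[
x\longmapsto g(x)+i/N,\qquad i=1,\ldots,N,
\]
with equal weights has a $C^r$ stationary density. The same holds for
every system of $N$ maps and $N$ weights that is sufficiently close to
it in $C^m(I)^N\times\R^N$.
\end{theorem}

\paragraph{Randomness of jets.}
At a fixed point $x$, the map $f_{n+1}$ changes the $j$th Taylor
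coefficient of $F_n$, divided by $F_n'(x)$, by an amount of order
$F_n'(x)^{j-1}$. Higher coefficients therefore record the random maps at
faster exponential rates. Summing these rates, we find that the first $k$
derivatives of $F_n$ lie in a given small box with probability at most
about $e^{-ck^2n}$ (Proposition~\ref{prop:jets}). This uses the law $\mu$
only at one fixed resolution, so it is stable under weak perturbations.
Since $k$ is at our disposal, the rate can be made as large as we wish.

\paragraph{Decoupling and iteration.}
We then transfer this randomness from the derivatives to the value
$F_n(x)$, by letting $x$ vary. Decoupling limits the number of graphs
that can correlate with a given high-frequency function on a short
interval (Lemma~\ref{lem:count}). A graph that correlates on several
such intervals is nearly determined by interpolation, and this is
unlikely by the jet estimate. Hence the law of $F_n(x)$ has small
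high-frequency part unless $x$ lies in a small exceptional set
(Proposition~\ref{prop:block}). This set is described at a much coarser
scale than the highest frequency treated. The same estimate with a
smaller $n$ therefore shows that the chain leaves it quickly
(Proposition~\ref{prop:escape}). Iteration gives \eqref{eq:decay}.

\begin{remark}[Sharpness]\label{rem:sharp}
Appendix~\ref{sec:sharp} verifies the following two facts.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $g(x)=x/\phi$, where $\phi$ is the golden ratio, the system in
Theorem~\ref{thm:open} has no stationary density for any $N$. So
nonlinearity cannot be dropped there, and nondegeneracy to order zero
does not suffice in Theorem~\ref{thm:main}.
\item A finite system of increasing contractions never has a $C^\infty$
stationary density. So $h_r$, $N_0$ and $\cU$ must depend on $r$.
\end{enumerate}
\end{remark}

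\begin{remark}[What is not proved]
The original problem of Erd\H os, with $b$ affine, is not settled here.
Laws carried by affine or M\"obius maps have degenerate jets, and our
method does not apply to them. We treat only uniform contractions in one
dimension, and we give no explicit value for $h_r$ or $N_0$.
\end{remark}

\paragraph{Related literature.}
The closest results on high smoothness for finitely supported laws are
those of Bourgain \cite{Bourgain12} and Benoist--Quint \cite{BQ} on
Furstenberg measures, and of Lindenstrauss--Varj\'u \cite{LV} on
self-similar measures in dimension at least three. They rest on spectral
gaps that are known for algebraic generators. For nonlinear systems on
the line, transversality gives absolute continuity at almost every
parameter \cite{BSSS}. Polynomial Fourier decay of individual nonlinear
self-conformal measures was proved in \cite{ARW,BS}; see the survey
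\cite{Sahlsten}. The exponent there is not large enough to give a
density. Open conditions for a density in $H^s$, for some $s>0$, are
known for random diffeomorphisms close to volume-preserving ones
\cite{BZ}. Open sets with high Sobolev regularity are known for the
different class of solenoidal skew products \cite{AGT}.

The deep input to our proof is the decoupling theorem of
Bourgain--Demeter--Guth \cite{BDG}. Passing from a curve to a cone by
repeated rescaling is due to Pramanik--Seeger \cite{PS}.
Lemma~\ref{lem:count} is a discrete relative of the local smoothing
estimates of Chen--Guo--Yang \cite{CGY} and the restricted projection
theorem of Gan--Guo--Wang \cite{GGW}. We prove it because we need the
dependence of the exponents on the degree. Using interpolation to
constrain graphs through a sparse set goes back to Bombieri--Pila
\cite{BP}. The last step iterates a fixed high-frequency gain, starting
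from the trivial bound on a characteristic function; Sun
\cite[Section~3.3]{Sun} uses such an iteration for a degenerate
Fokker--Planck equation. The rank argument in
Section~\ref{sec:finite} is the standard one of discrete-time control
theory \cite{JS}.

\paragraph{Assumptions and conventions.}

\begin{assumption}[Maps and laws]\label{ass:main}
Fix $0<\alpha<\beta<1$, an integer $m\ge3$ and $A>1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\cK$ is the set of $f\in C^m(\R)$ with $\alpha\le f'\le\beta$ and
$|f^{(j)}|\le A$ for $2\le j\le m$. It carries the topology of locally
uniform convergence.
\item $\cM$ is the set of Borel probability measures $\mu$ on $\cK$ with
$\int e^{2|f(0)|}\dd\mu(f)\le A$. It carries the weak topology, which is
metrizable.
\end{enumerate}
\end{assumption}

A \emph{word} is a finite composition of elements of $\cK$. We write
$\Pb_x,\E_x$ for the chain $X_n=F_n(x)$, and $\nu_{n,x}$ for the law of
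$X_n$. Put $a=\max\{1,\log(1/\alpha)\}$ and
$\widehat\nu(\xi)=\int e^{i\xi x}\dd\nu(x)$. The \emph{spectrum} of a
function is the support of its Fourier transform, and $|S|$ is the
Lebesgue measure of $S$. Constants $C$ may vary between occurrences. They
may depend on $\alpha,\beta,m,A,\mu_0$ and on parameters already fixed,
but not on $n$, $x$, $\xi$, the scale $\tau$, or the law $\mu$ in the
neighborhood under discussion.

\paragraph{Arrangement of the paper.}
Section~\ref{sec:prelim} contains the moment bounds and the jet estimate.
Section~\ref{sec:main} proves Theorem~\ref{thm:main}.
Section~\ref{sec:examples} checks nondegeneracy in the two families of
examples and deduces Theorems~\ref{thm:bernoulli} and~\ref{thm:open}.
Appendix~\ref{sec:sharp} gives the counterexamples.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Moments and distortion}

\begin{lemma}\label{lem:basic}
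Let $\mu\in\cM$ and $C_0=A^{1/(2-2\beta)}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item We have $\E_xe^{2|X_n|}\le C_0^2e^{2\beta^n|x|}$. Hence, for every
event $\mathcal E$,
\begin{equation}\label{eq:weight}
\E_x[e^{|X_n|};\mathcal E]\le C_0e^{\beta^n|x|}\,\Pb_x(\mathcal E)^{1/2}.
\end{equation}
\item We have $\alpha^n\le F_n'\le\beta^n$ and $|F_n^{(j)}|\le CF_n'$
for $1\le j\le m$.
\item If $\mu_i\to\mu$ and $x_i\to x$, then for fixed $n$ the law of
$j^{m-1}_{x_i}F_n$ under $\mu_i$ converges weakly to that of
$j^{m-1}_xF_n$ under $\mu$.
\item There is a unique stationary measure $\nu_\mu$. It satisfies
$\int e^{2|x|}\dd\nu_\mu\le C_0^2$, and $\widehat\nu_\mu(\xi)$ is
continuous in $\mu$ for each $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|X_n|\le\beta^n|x|+\sum_{i\le n}\beta^{n-i}|f_i(0)|$, and
Jensen's inequality gives $\E e^{2\beta^j|f_i(0)|}\le A^{\beta^j}$.
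Independence and Cauchy--Schwarz now prove (i).

For (ii), suppose the bound holds through order $j<m$, for all $n$. The
derivatives of orders $1,\ldots,j$ of
$\log F_n'=\sum_{l<n}(\log f_{l+1}')\circ F_l$ are then at most
$C\sum_l\beta^l$. Differentiating $F_n'=\exp(\log F_n')$ a total of $j$
times gives the bound at order $j+1$.

On $\cK$, locally uniform convergence implies that of the derivatives
through order $m-1$. So $j_x^{m-1}F_n$ is continuous in
$(x,f_1,\ldots,f_n)$, which proves (iii).

The backward compositions $f_1\circ\cdots\circ f_n(x)$ converge almost
surely to a limit independent of $x$. Its law is the unique stationary
measure, and Fatou's lemma gives the moment bound. Finally,
$|\widehat\nu_\mu(\xi)-\E e^{i\xi F_n(0)}|\le C|\xi|\beta^n$ uniformly in
$\mu$, so the continuity follows from (iii).
\end{proof}

\subsection{Anti-concentration of jets}

\begin{proposition}\label{prop:jets}
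Let $2\le k\le m-1$, and let $\mu_0\in\cM$ be nondegenerate to order $k$.
There is a neighborhood of $\mu_0$ on which, for all $n\ge1$, $x\in\R$
and $y\in\R^k$,
\begin{equation}\label{eq:jets}
\Pb\bigl(|F_n^{(j)}(x)-y_j|\le\alpha^{2kn}\text{ for }1\le j\le k\bigr)
\le Ce^{|x|}\beta^{k(k-1)n/8}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the group of polynomials $s+c_2s^2+\cdots+c_ks^k$
under composition modulo $s^{k+1}$. Left and right translations are
triangular with unit diagonal in the coordinates $c_j$, so they preserve
Lebesgue measure. The dilation $(\delta_\varrho p)(s)=p(\varrho s)/\varrho$
is an automorphism. It multiplies $c_j$ by $\varrho^{j-1}$, and volume by
$\varrho^Q$, where $Q=k(k-1)/2$. Define $\cN_xF\in\mathcal G$ as the
Taylor polynomial of $(F(x+s)-F(x))/F'(x)$. The chain rule reads
\begin{equation}\label{eq:cocycle}
\cN_x(H\circ F)=\delta_{F'(x)}(\cN_{F(x)}H)\cdot\cN_xF .
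\end{equation}
By Lemma~\ref{lem:basic}(ii), there is a box
$\cB=\{\max_j|c_j|\le C\}$, with $C\ge1$, that contains $\cN_xF$ for all
$x$ and all words $F$. Let $\cB'$ be a box of the same form containing
$\cB^{-1}\cB$.

\emph{Step 1: the law $\mu_0$.} We claim that, under $\mu_0$,
\begin{equation}\label{eq:step1}
\Pb(\cN_xF_T\in S)\le Ce^{|x|}\bigl(|S|+\alpha^{QT}\bigr)
\end{equation}
for all Borel sets $S\subset\mathcal G$ and all multiples $T$ of $t_0$.
Divide time into blocks of length $t_0$. For a block started at $y$, the
triple $Z=(F_{t_0}(y),F_{t_0}'(y),\cN_yF_{t_0})$ has a density $p_y$
depending continuously on $y$ in $L^1$. Call the block \emph{regular} if
$|y|\le R$, $|Z_1|\le\Lambda$ and $p_y(Z)\le\Lambda$. The family
$\{p_y:|y|\le R\}$ is compact in $L^1$, hence tight and uniformly
integrable. By \eqref{eq:weight}, we can therefore choose first $R$ and
then $\Lambda$ so that
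\[
\E_y[e^{|X_{t_0}|};\text{ the block is not regular}]
\le\tfrac12\alpha^{Qt_0}e^{|y|}\qquad(y\in\R).
\]
Thus the probability that none of the first $i$ blocks is regular is at
most $2^{-i}\alpha^{Qt_0i}e^{|x|}$.

Now consider block $i+1$, and condition on all the other blocks. If $H$
is the composition of the later blocks, \eqref{eq:cocycle} gives
\[
\cN_xF_T=\delta_w\bigl(\delta_{Z_2}(\cN_{Z_1}H)\cdot Z_3\bigr)
\cdot\cN_xF_{it_0},\qquad w=F_{it_0}'(x)\ge\alpha^{it_0}.
\]
For fixed $Z_1,Z_2$, the values of $Z_3$ for which this belongs to $S$
form a set of measure $w^{-Q}|S|$. Since $0<Z_2<1$, the conditional
probability that block $i+1$ is regular and $\cN_xF_T\in S$ is at most
$2\Lambda^2\alpha^{-Qt_0i}|S|$. Summing over the first regular block, and
adding the probability that there is none, proves \eqref{eq:step1}.

\emph{Step 2: nearby laws.} Put $\varrho=\beta^T$. By \eqref{eq:step1},
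under $\mu_0$ we have
\begin{equation}\label{eq:step2a}
\Pb\bigl(\cN_xF_T\in\delta_\varrho(\cB')p\bigr)\le C_1e^{|x|}\varrho^Q
\qquad(p\in\mathcal G),
\end{equation}
with $C_1$ independent of $T$. Fix $T$ so large that $\varrho\le1/2$ and
$C_0(2C_1)^{1/2}\varrho^{Q/4}\le1$. Then fix $R'$ with
$C_0e^{-R'/2}\le\varrho^{Q/4}$.

For $|x|\le R'$, the bound \eqref{eq:step2a} holds with $2C_1$ in place
of $C_1$ on a neighborhood of $\mu_0$. Indeed, otherwise it fails along
sequences $\mu_i\to\mu_0$, $x_i$, $p_i$. The $p_i$ are bounded because
$\cN_xF_T\in\cB$, so we may assume that $x_i$ and $p_i$ converge. As
$\delta_\varrho(\cB')$ is closed, Lemma~\ref{lem:basic}(iii) and the
portmanteau theorem contradict \eqref{eq:step2a}. Now apply
\eqref{eq:weight}, using this bound for $|x|\le R'$ and the bound one for
$|x|>R'$. On the neighborhood we obtain
\begin{equation}\label{eq:step2}
\E_x\bigl[e^{|X_T|};\cN_xF_T\in\delta_\varrho(\cB')p\bigr]
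\le\varrho^{Q/4}e^{|x|}\qquad(x\in\R,\ p\in\mathcal G).
\end{equation}

\emph{Step 3: iteration.} We prove by induction that
\begin{equation}\label{eq:step3}
\Pb\bigl(\cN_xF_n\in\delta_{\alpha^n}(\cB)p\bigr)
\le e^{|x|}\varrho^{Q\lfloor n/T\rfloor/4}\qquad(x\in\R,\ p\in\mathcal G).
\end{equation}
This is trivial for $n<T$. For $n\ge T$, write $F_n=H\circ F_T$ and
$w=F_T'(x)\in[\alpha^T,\varrho]$. By \eqref{eq:cocycle}, the event in
\eqref{eq:step3} implies both
\[
\cN_xF_T\in\delta_w(\cB)^{-1}\delta_{\alpha^n}(\cB)p
\subset\delta_\varrho(\cB')p
\quad\text{and}\quad
\cN_{X_T}H\in\delta_{\alpha^n/w}(\cB)p'\subset\delta_{\alpha^{n-T}}(\cB)p',
\]
where $p'$ is determined by $p$ and $F_T$. Condition on $F_T$, apply the
induction hypothesis to $H$, and use \eqref{eq:step2}. This proves
\eqref{eq:step3}.

Finally, suppose that two words $F,\widetilde F$ of length $n$ both
satisfy the condition in \eqref{eq:jets}. By Lemma~\ref{lem:basic}(ii),
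the coefficients of $\cN_xF$ and $\cN_x\widetilde F$ differ by at most
$C\alpha^{(2k-1)n}$. The group operations are polynomial, so the
coefficients of $\cN_xF\cdot(\cN_x\widetilde F)^{-1}$ are at most
$C\alpha^{(2k-1)n}\le\alpha^{(k-1)n}$ for large $n$. Thus
$\cN_xF\in\delta_{\alpha^n}(\cB)\,\cN_x\widetilde F$, and
\eqref{eq:step3} gives \eqref{eq:jets}. Bounded values of $n$ are
absorbed in $C$.
\end{proof}

\section{Decoupling estimates and the proof of Theorem~\ref{thm:main}}
\label{sec:main}

Section~\ref{sec:count} is deterministic and counts the words that
correlate with a high-frequency function. Section~\ref{sec:block}
combines this count with Proposition~\ref{prop:jets} to gain a factor
$e^{-Kn}$ in $n$ steps, for any prescribed $K$, outside an exceptional
set of starting points. Section~\ref{sec:escape} bounds the time needed
to leave that set, and Section~\ref{sec:completion} iterates the gain.

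\subsection{Counting resonant words}\label{sec:count}

We use the following theorem of Bourgain--Demeter--Guth \cite{BDG}. See
also \cite{GLYZ} for its formulation with Fourier supports.

\begin{theorem}[Decoupling for the moment curve]\label{thm:BDG}
Let $d\ge2$, $p=d(d+1)$ and $\epsilon>0$. Let $g_1,\ldots,g_N$ be
Schwartz functions on $\R^d$ such that the spectrum of $g_i$ lies within
distance $N^{-d}$ of the arc $\{(t,t^2,\ldots,t^d):(i-1)/N\le t\le i/N\}$.
Then
$\|\sum_ig_i\|_p\le C_{d,\epsilon}N^\epsilon(\sum_i\|g_i\|_p^2)^{1/2}$.
\end{theorem}

Given an integer $M$, we can thus fix $N=N(M)\ge2$ so large that, by
H\"older's inequality,
\begin{equation}\label{eq:dec}
\Bigl\|\frac1N\sum_ig_i\Bigr\|_p^p\le N^{-p/2}\sum_i\|g_i\|_p^p
\qquad\text{for all }2\le d\le M .
\end{equation}
By Fubini's theorem, \eqref{eq:dec} remains true for functions of
additional variables, provided that the projections of their spectra to
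$\R^d$ satisfy the hypothesis. Put $\theta=N^{-M}/(2M)$.

\begin{lemma}[Resonant words]\label{lem:count}
Let $B\ge4$ and $M\ge B^3$ be integers with $M+2\le m$. Let $\tau=N^{-u}$
with $u$ a sufficiently large integer, and let $\lambda=\tau^{-\ell}$
with $B^3\le\ell\le M$. Divide an interval $J=[x_J,x_J+\tau^B]$ into
intervals $\omega$ of length $\tau^{B^2}$. For each $\omega$, choose
$x_\omega\in\omega$ and a continuous function $v_\omega:\R\to\mathbb C$
with $|v_\omega|\le1$ and spectrum in $[\lambda,(1+\theta)\lambda]$. Call
a word $F$ \emph{resonant on $J$} if
\[
|F(x_J)|\le\lambda\qquad\text{and}\qquad
\Bigl|\avg_{\omega\subset J}v_\omega(F(x_\omega))\Bigr|\ge\tau .
\]
Then the resonant words can be divided into at most
$\tau^{-9\ell^2/B^2}$ classes so that any $F,\widetilde F$ in the same
class satisfy
\begin{equation}\label{eq:class}
|F^{(j)}(x_J)-\widetilde F^{(j)}(x_J)|\le\lambda^{-1/2}
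\qquad(0\le j\le\ell/(2B)).
\end{equation}
The threshold for $u$ does not depend on $\ell$, $J$, $x_\omega$ or
$v_\omega$.
\end{lemma}

\begin{proof}
Translate so that $x_J=0$. We first sort the words by the integer part of
$F(0)$, which takes at most $3\lambda$ values. After translating $F$ and
the $v_\omega$, we may assume $|F(0)|\le1$.

\emph{Step 1: reduction to a level set.} Put $k=\lceil\ell/B\rceil$ and
$\gamma(x)=(1,x,\ldots,x^k)$. Let $c(F)\in\R^{k+1}$ be the vector of
Taylor coefficients of $F$ at $0$. These vectors lie in a fixed ball, and
\[
|F(x)-c(F)\cdot\gamma(x)|\le C\tau^{B(k+1)}\le C\tau^2/\lambda
\qquad(x\in J).
\]
Tile $\R^{k+1}$ by boxes with side lengths
$\tau^2\min\{1,\tau^{\ell-Bj}\}$, $0\le j\le k$. Words whose coefficient
vectors lie in the same box satisfy \eqref{eq:class}. It therefore
suffices to count the boxes containing $c(F)$ for some resonant $F$.
Since $\sum_{j\ge0}(\ell-Bj)_+\le\ell+\ell^2/(2B)$ and
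$2(k+1)+\ell\le\ell^2/B^2$, each box has volume
\begin{equation}\label{eq:volume}
V\ge\tau^{\ell^2/(2B)+\ell^2/B^2}.
\end{equation}

Fix a Schwartz function $0\le\psi\le1$ on $\R^{k+1}$, with spectrum in
the unit ball, such that $\psi\ge1/2$ on all the boxes in question. For
an interval $I\subset J$ obtained by repeated $N$-fold subdivision, with
$|I|\ge\tau^{B^2}$, define
\[
g_I(c)=\psi(c)\avg_{\omega\subset I}v_\omega\bigl(c\cdot\gamma(x_\omega)\bigr).
\]
For $x\in J$, the quantity $c\cdot\gamma(x)$ varies by at most
$C\tau^2/\lambda$ as $c$ ranges over one box. Bernstein's inequality
gives $|v_\omega'|\le2\lambda$. Hence $|g_J|\ge\tau/4$ on every box to be
counted.

\emph{Step 2: one decoupling step.} For an integer $B\le b<B^2$, set
\[
d_b=\Bigl\lfloor\frac{\ell-1}{b+1}\Bigr\rfloor,\qquad p_b=d_b(d_b+1).
\]
Then $2\le d_b\le k$. Let $I=[y,y+|I|]$ with
$\tau^{b+1}<|I|\le\tau^b$. We claim that
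\begin{equation}\label{eq:onestep}
\|g_I\|_{p_b}^{p_b}\le N^{1-p_b/2}\max_{I'}\|g_{I'}\|_{p_b}^{p_b},
\end{equation}
where $I'$ runs over the $N$ children of $I$. The spectrum of $g_{I'}$
consists of points $\zeta\gamma(x)+e$ with $x\in I'$,
$\lambda\le\zeta\le(1+\theta)\lambda$ and $|e|\le1$. Let $\mathcal L$ be
the invertible linear map with $\mathcal L\gamma(x)=\gamma((x-y)/|I|)$.
For $1\le j\le d_b$,
\[
|(\mathcal Le)_j|\le2^j|I|^{-j}\le2^M\tau^{-(\ell-1)}=2^M\tau\lambda .
\]
So the $j$th coordinate of $\lambda^{-1}\mathcal L(\zeta\gamma(x)+e)$ is
within $\theta+2^M\tau$ of $t^j$, where $t=(x-y)/|I|$. For small $\tau$
we have $M(\theta+2^M\tau)\le N^{-M}$. Thus, after a linear change of
variables, \eqref{eq:dec} applies in the coordinates $1,\ldots,d_b$.
Since $g_I$ is the average of the $g_{I'}$, this proves
\eqref{eq:onestep}.

\emph{Step 3: summing the exponents.} For each $b$ there are $u$ steps
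of the form \eqref{eq:onestep}. Since $|g_I|\le1$ and $p_{b+1}\le p_b$,
we have $\|g_I\|_{p_b}^{p_b}\le\|g_I\|_{p_{b+1}}^{p_{b+1}}$, which lets
us pass from $b$ to $b+1$. At the last level we use
$\|g_\omega\|_p^p\le\|\psi\|_1$. This gives
$\|g_J\|_{p_B}^{p_B}\le C\tau^\Sigma$, where
\begin{align*}
\Sigma=\sum_{b=B}^{B^2-1}\Bigl(\frac{p_b}2-1\Bigr)
&\ge\sum_{b=B}^{B^2-1}\Bigl(\frac{\ell^2}{2(b+1)^2}-\frac{3\ell}{b+1}\Bigr)\\
&\ge\frac{\ell^2}2\Bigl(\frac1B-\frac2{B^2}\Bigr)-3\ell\log B
\ge\frac{\ell^2}{2B}-\frac{4\ell^2}{B^2}.
\end{align*}
The last inequality uses $\ell\ge B^3$. Also $p_B\le2\ell^2/B^2$. By
Chebyshev's inequality and \eqref{eq:volume}, the number of boxes is at
most $C(4/\tau)^{p_B}\tau^\Sigma/V\le C\tau^{-7\ell^2/B^2}$. Multiplying
by $3\lambda\le3\tau^{-\ell^2/B^2}$ and taking $\tau$ small completes the
proof.
\end{proof}

\subsection{The gain in one block}\label{sec:block}

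Fix a smooth even function $\varphi$ that equals one on $[-1,1]$ and
vanishes outside $[-2,2]$. Let $S_\Lambda$ be the Fourier multiplier with
symbol $\varphi(\cdot/\Lambda)$. Given an integer $K\ge2$, define the
following parameters in order:
\begin{equation}\label{eq:parameters}
\begin{gathered}
\kappa=3K+3a,\qquad c_*=\frac{\log(1/\beta)}{4096},\qquad
B\text{ the least even integer}\ge\max\{4,10\kappa/c_*\},\\
L=\lceil2\kappa B^3\rceil,\qquad M=6L^2 .
\end{gathered}
\end{equation}
They depend only on $K,\alpha,\beta$. From now on we assume that
$m\ge M+2$ and that $\mu_0$ is nondegenerate to order $m-1$. Put
\[
\Pi_n=S_{e^{Mn}}-S_{e^{Ln}}.
\]

\begin{proposition}[Gain outside an exceptional set]\label{prop:block}
There are a neighborhood of $\mu_0$ and an integer $n_*$ with the
following property. For each $\mu$ in the neighborhood and each
$n\ge n_*$, there is a set $E_n\subset[-n,n]$ such that:
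\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $|E_n|\le e^{-Kn}$, and $E_n$ is a union of closed intervals of a
grid that does not depend on $\mu$ and has mesh at least $e^{-Ln}$;
\item $\|\Pi_n\nu_{n,x}\|_1\le e^{-Kn}$ for every
$x\in G_n:=[-n,n]\setminus E_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a neighborhood on which Proposition~\ref{prop:jets} holds for all
$2\le k\le m-1$. Throughout the proof $n$ is large. Choose
$\tau=N^{-u}$ with $e^{-\kappa n}/N<\tau\le e^{-\kappa n}$. We use three
nested grids in $[-n,n]$. Their intervals are denoted by $I$, $J$ and
$\omega$, and have lengths $\tau$, $\tau^B$ and
$\tau^{B^2}\ge e^{-Ln}$, respectively.

\emph{Step 1: narrow frequency bands.} A smooth partition of unity in the
logarithm of the frequency writes the kernel of $\Pi_n$ as a sum of at
most $Cn$ Schwartz kernels $\chi$ with $\|\chi\|_1\le1$. Each has
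spectrum in $[\lambda,(1+\theta)\lambda]$ or in the reflected interval,
for some $e^{Ln}/2\le\lambda\le2e^{Mn}$. Writing $\lambda=\tau^{-\ell}$,
we have $B^3\le\ell\le M$. We will show that, for each $\chi$ and each
$I$,
\begin{equation}\label{eq:band}
\avg_{\omega\subset I}\ \sup_{x\in\omega}\|\chi*\nu_{n,x}\|_1\le C\tau .
\end{equation}
Summing over $\chi$ and $I$ then gives
\[
\sum_\omega|\omega|\sup_{x\in\omega}\|\Pi_n\nu_{n,x}\|_1
\le Cn^2\tau\le e^{-2Kn}.
\]
The proposition follows by taking for $E_n$ the union of the $\omega$ on
which this supremum exceeds $e^{-Kn}$.

Choose $x_\omega\in\omega$ attaining the supremum in \eqref{eq:band}. By
duality there is a function $h_\omega$ with $|h_\omega|\le1$ such that
$v_\omega(y)=\int h_\omega(y')\chi(y'-y)\dd y'$ satisfies
$\E v_\omega(F_n(x_\omega))=\|\chi*\nu_{n,x_\omega}\|_1$. We have
$|v_\omega|\le1$. After complex conjugation if necessary, the spectrum of
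$v_\omega$ lies in $[\lambda,(1+\theta)\lambda]$. The left side of
\eqref{eq:band} equals
\begin{equation}\label{eq:average}
\E\avg_{J\subset I}\ \avg_{\omega\subset J}v_\omega(F_n(x_\omega)).
\end{equation}

\emph{Step 2: words with few resonances.} By Lemma~\ref{lem:basic}, the
event $\sup_I|F_n|>\lambda$ has probability at most
$Ce^{n-\lambda}\le\tau$. Put $q=B/2$. Call a word \emph{bad} if it is
resonant on $q$ intervals $J_1,\ldots,J_q\subset I$ whose left endpoints
are pairwise at distance at least $\tau^2$. If $F_n$ is not bad, its
resonant intervals are covered by $q$ intervals of length $3\tau^2$. They
then make up a proportion at most $3q\tau$ of all $J\subset I$. If also
$\sup_I|F_n|\le\lambda$, the double average in \eqref{eq:average} has
modulus at most $(3q+1)\tau$. It remains to prove that
\begin{equation}\label{eq:bad}
\Pb(F_n\text{ is bad})\le C\tau .
\end{equation}

\emph{Step 3: interpolation.} Sort the bad words into groups according to
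the intervals $J_1,\ldots,J_q$ and the class, given by
Lemma~\ref{lem:count}, on each of them. The number of groups is at most
\begin{equation}\label{eq:groups}
\bigl(\tau^{-B}\tau^{-9\ell^2/B^2}\bigr)^q\le\tau^{-5\ell^2/B}
\le Ce^{5\kappa\ell^2n/B}\le Ce^{c_*\ell^2n/2}.
\end{equation}
Let $D$ be the difference of two words in the same group. Put
$s=\lfloor\ell/(2B)\rfloor$ and $d=qs$, so that $\ell/8\le d\le\ell/4$.
Let $P$ be the Hermite interpolant of degree less than $d$ that matches
$D,D',\ldots,D^{(s-1)}$ at the points $x_{J_1},\ldots,x_{J_q}$. Since
$|D^{(d)}|\le C$, we have $|D-P|\le C\tau^d$ on $I$.

Rescale $I$ to unit length. The interpolation data remain bounded by
$\lambda^{-1/2}$, by \eqref{eq:class}, and distinct nodes are at distance
at least $\tau$. All divided differences are therefore at most
$C\lambda^{-1/2}\tau^{-d}$. Newton's formula gives
$|P|\le C\tau^{\ell/2-d}\le C\tau^d$ on $I$. Thus $|D|\le C\tau^d$ on $I$.

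The Taylor polynomial of $D$ of degree $d-1$ at the left endpoint $x_I$
is then also bounded by $C\tau^d$ on $I$. Equivalence of norms on
polynomials yields $|D^{(j)}(x_I)|\le C\tau^{d-j}$ for $j<d$. With
$k=\lfloor d/2\rfloor$ and $\kappa>2a$, we obtain
\[
|D^{(j)}(x_I)|\le C\tau^k\le\alpha^{2kn}\qquad(1\le j\le k).
\]
Since $\ell\ge64$ and $k\ge\ell/16-1/2$, we have
$k(k-1)/8\ge\ell^2/4096$. By Proposition~\ref{prop:jets}, the event that
$F_n$ belongs to a given group is contained in an event of probability at
most $Ce^{n-c_*\ell^2n}$. Together with \eqref{eq:groups}, this bounds
the left side of \eqref{eq:bad} by $Ce^{n-c_*\ell^2n/2}$. Finally,
$c_*\ell^2/2\ge c_*B^6/2\ge\kappa+1$, which proves \eqref{eq:bad}.
\end{proof}

\subsection{Escape from the exceptional sets}\label{sec:escape}

Put $z=e^{K/8}$. Given $n_0$, write $n_j=L^jn_0$, and let
$\sigma_j=\inf\{t\ge0:X_t\in G_{n_j}\}$.

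\begin{proposition}[Exponential moment of the escape time]
\label{prop:escape}
There are $n_0\ge n_*$ and a neighborhood $\cU$ of $\mu_0$ on which
\begin{equation}\label{eq:escape}
\E_xz^{\sigma_j}\le Ce^{|x|}z^{n_j}\qquad(j\ge0,\ x\in\R),
\end{equation}
with $C$ independent of $j$.
\end{proposition}

\begin{proof}
\emph{Step 1: from one scale to the next.} Let $n\ge n_*$ and
$x\in G_n$. The set $E_{Ln}$ has measure at most $e^{-KLn}$ and consists
of grid intervals of some length $\delta\ge e^{-L^2n}$. Take a
nonnegative Schwartz function that is at least one on $[0,1]$ and has
spectrum in $[-1,1]$. Summing its rescaled translates over these
intervals gives a function $w$ with spectrum in $[-1/\delta,1/\delta]$
such that
\[
\mathbf 1_{E_{Ln}}\le w\le C,\qquad\|w\|_1\le Ce^{-KLn}.
\]
Since $M\ge L^2$, we have $S_{e^{Mn}}w=w$. Using
Proposition~\ref{prop:block}(ii) and
$\|S_{e^{Ln}}\nu_{n,x}\|_\infty\le Ce^{Ln}$, we get
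\[
\Pb_x(X_n\in E_{Ln})\le\int w\,\Pi_n\nu_{n,x}+\int w\,S_{e^{Ln}}\nu_{n,x}
\le Ce^{-Kn}+Ce^{Ln-KLn}\le Ce^{-Kn}.
\]
Also $\Pb_x(|X_n|>Ln)\le Ce^{-Ln}\le Ce^{-Kn}$, because $\beta^n|x|\le C$.
By \eqref{eq:weight},
\begin{equation}\label{eq:rung}
\E_x[e^{|X_n|};X_n\notin G_{Ln}]\le C_2e^{-Kn/2}\qquad(x\in G_n),
\end{equation}
where $C_2$ does not depend on $n$.

\emph{Step 2: the initial scale.} We choose $n_0$ and $\cU$ so that
\begin{equation}\label{eq:base}
z^{t_0}\E_x[e^{|X_{t_0}|};X_{t_0}\notin G_{n_0}]\le\tfrac14e^{|x|}
\quad(x\in\R),\qquad
C_2z^{t_0}\sum_{i\ge0}e^{-Kn_i/4}\le\tfrac14 .
\end{equation}
The second inequality holds for all large $n_0$. By \eqref{eq:weight},
the first holds for $|x|>R$ if $R$ is large, whatever $n_0$ is. For
$|x|\le R$ it suffices to have
$\Pb_x(X_{t_0}\notin G_{n_0})\le\epsilon:=(4C_0z^{t_0})^{-2}$.

For large $n_0$, Lemma~\ref{lem:basic} gives
$\Pb_x(|X_{t_0}|>n_0)\le\epsilon/2$ for all $\mu\in\cM$ and $|x|\le R$.
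Under $\mu_0$, the densities of $X_{t_0}$ for $|x|\le R$ are uniformly
integrable. So for large $n_0$ they give mass at most $\epsilon/4$ to
every set of measure at most $e^{-Kn_0}$. Fix such an $n_0$. The set
$E_{n_0}$ depends on $\mu$, but it belongs to a finite family of closed
sets of measure at most $e^{-Kn_0}$. By Lemma~\ref{lem:basic}(iii),
compactness of $[-R,R]$ and the portmanteau theorem, there is a
neighborhood $\cU$ on which $\Pb_x(X_{t_0}\in E_{n_0})\le\epsilon/2$ for
$|x|\le R$. This proves \eqref{eq:base}.

\emph{Step 3: repeated attempts.} An \emph{attempt} proceeds as follows.
Run the chain for $t_0$ steps and test whether it is in $G_{n_0}$. After
a successful test for $G_{n_i}$ with $i<j$, run it for $n_i$ more steps
and test whether it is in $G_{n_{i+1}}$. The attempt ends at the first
failed test, or succeeds when the test for $G_{n_j}$ is passed. Let
$\zeta$ be its duration. The test for $G_{n_{i+1}}$ takes place at time
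$t_0+n_0+\cdots+n_i\le t_0+2n_i$. In particular $\zeta\le t_0+n_j$. By
\eqref{eq:rung}, \eqref{eq:base} and the Markov property,
\[
\E_x[z^\zeta e^{|X_\zeta|};\text{ failure}]
\le\tfrac14e^{|x|}+\sum_{i\ge0}z^{t_0+2n_i}C_2e^{-Kn_i/2}
\le\tfrac12e^{|x|}.
\]
After each failure, start a new attempt. If $\zeta_l$ is the total
duration of the first $l$ attempts, the strong Markov property gives
$\E_x[z^{\zeta_l};\text{ all $l$ attempts fail}]\le2^{-l}e^{|x|}$. Some
attempt therefore succeeds almost surely, and summing over $l$ gives
$\E_xz^{\sigma_j}\le2z^{t_0+n_j}e^{|x|}$.
\end{proof}

\subsection{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=\lceil32a(r+2)\rceil$, define the parameters by
\eqref{eq:parameters}, and put $m_0=M+2$. Let $\cU$ and $n_0$ be given by
Proposition~\ref{prop:escape}, and let $\mu\in\cU$. For large $|\xi|$,
let $j$ be the largest index with $e^{3Ln_j}\le|\xi|$. Write $n=n_j$ and
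$\sigma=\sigma_j$. Then
\begin{equation}\label{eq:window}
e^{3Ln}\le|\xi|<e^{3L^2n},\qquad\text{so}\qquad
e^{Ln}\le|\xi|^{1/3},\quad e^{Mn}\ge|\xi|^2 .
\end{equation}
Put $T=\lfloor\log|\xi|/(2a)\rfloor$ and
\[
u_t(x)=\E e^{i\xi F_t(x)},\qquad
U=\max_{0\le t\le T}\ \sup_x\,z^te^{-|x|}|u_t(x)| .
\]
Since $|u_t|\le1$, the number $U$ is finite.

\emph{Step 1: the frequencies of $u_t$.} We claim that
\begin{equation}\label{eq:localized}
\|u_t-\Pi_nu_t\|_\infty\le C|\xi|^{-K/6}\qquad(0\le t\le T).
\end{equation}
By Lemma~\ref{lem:basic}(ii), $\|u_t^{(K)}\|_\infty\le C|\xi|^K$. Hence
$\|u_t-S_{e^{Mn}}u_t\|_\infty\le Ce^{-KMn}|\xi|^K\le C|\xi|^{-K}$. For
the low frequencies, note that
$|\xi|F_t'\ge|\xi|e^{-aT}\ge|\xi|^{1/2}$, and that the first $K$
derivatives of $1/F_t'$ are at most $C/F_t'$. Integrating by parts $K$
times in the convolution that defines $S_{e^{Ln}}e^{i\xi F_t}$ bounds it
by $C(e^{Ln}|\xi|^{-1/2})^K\le C|\xi|^{-K/6}$. This proves
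\eqref{eq:localized}.

\emph{Step 2: a good starting point.} Let $\widetilde\Pi_n$ be
convolution with the kernel of $\Pi_n$ restricted to $[-1,1]$. By rapid
decay and \eqref{eq:window}, the discarded part of the kernel has $L^1$
norm at most $C(e^{Ln})^{-3LK}\le C|\xi|^{-K}$. Let $y\in G_n$ and
$\eta=\widetilde\Pi_n\nu_{n,y}$. Proposition~\ref{prop:block} gives
$\|\eta\|_1\le Ce^{-Kn}$, and Lemma~\ref{lem:basic}(i) gives
$\int e^{2|x|}|\eta|\dd x\le C$. By Cauchy--Schwarz,
$\int e^{|x|}|\eta|\dd x\le Ce^{-Kn/2}$. For $n\le t\le T$, the Markov
property and \eqref{eq:localized} give
\[
u_t(y)=\int u_{t-n}\dd\nu_{n,y}=\int u_{t-n}\,\eta\dd x+O(|\xi|^{-K/6}).
\]
Since $z^T\le|\xi|^{K/16}$, we conclude that
\begin{equation}\label{eq:good}
z^t|u_t(y)|\le Cz^n\bigl(1+e^{-Kn/2}U\bigr)\qquad(y\in G_n,\ 0\le t\le T).
\end{equation}
For $t<n$ this holds simply because $|u_t|\le1$.

\emph{Step 3: an arbitrary starting point.} Apply the strong Markov
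property at $\sigma$, and then \eqref{eq:good} and \eqref{eq:escape}. For
$t\le T$,
\begin{align*}
z^t|u_t(x)|
&\le\E_x\bigl[z^\sigma z^{t-\sigma}|u_{t-\sigma}(X_\sigma)|;\sigma\le t\bigr]
+z^t\Pb_x(\sigma>t)\\
&\le Ce^{|x|}z^{2n}\bigl(1+e^{-Kn/2}U\bigr).
\end{align*}
Thus $U\le Cz^{2n}+Ce^{-Kn/4}U$. If $|\xi|$ is large, so is $n$, and the
last term can be absorbed. Hence $U\le Cz^{2n}$. By stationarity and
Lemma~\ref{lem:basic}(iv),
\[
|\widehat\nu_\mu(\xi)|=\Bigl|\int u_T\dd\nu_\mu\Bigr|\le Cz^{2n-T}.
\]
Since $L\ge3a$, we have $2n\le\log|\xi|/(4a)$. The right side is
therefore at most $C|\xi|^{-K/(32a)}\le C|\xi|^{-r-2}$. This proves
\eqref{eq:decay}, and Fourier inversion gives (i). Part (ii) follows from
\eqref{eq:decay}, Lemma~\ref{lem:basic}(iv) and dominated convergence.

For (iii), it suffices to show that nondegenerate laws are dense. Let $p$
be uniformly distributed in a small $L^2$ ball, centered at zero, in the
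space of real trigonometric polynomials of degree at most $m$. Put
$\widetilde f(x)=\frac{\alpha+\beta}2x+p(x)$. If the ball is small
enough, then $\widetilde f\in\cK$ and $e^{2|\widetilde f(0)|}\le A$. Let
$f$ have law $\mu\in\cM$ and be independent of $p$. By convexity, the law
of $(1-\epsilon)f+\epsilon\widetilde f$ belongs to $\cM$, and it tends to
$\mu$ as $\epsilon\to0$. The linear map $p\mapsto j_x^{m-1}p$ is onto
$\R^m$, so $j_x^{m-1}p$ has a density. By translation invariance, this
density does not depend on $x$. The jet of
$(1-\epsilon)f+\epsilon\widetilde f$ is thus the sum of a vector with a
fixed density and an independent vector that is continuous in $x$. Its
density is continuous in $x$ in $L^1$, as required.
\end{proof}

\section{Nonlinear Bernoulli convolutions and finite systems}
\label{sec:examples}

Let $\mathcal J^k=\{(y_0,\ldots,y_k)\in\R^{k+1}:y_1>0\}$, for $k\ge1$.
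Increasing diffeomorphisms of $\R$ act on $\mathcal J^k$ by composition
on the left. A vector field $v\partial$ on $\R$, which we identify with
the function $v$, thus induces a field $v^{[k]}$ on $\mathcal J^k$. Its
value at $j_x^kF$ is $j_x^k(v\circ F)$. The map $v\mapsto v^{[k]}$
preserves the bracket $[v,w]=vw'-wv'$. The following lemma is a form of
Lie's classification of Lie algebras of vector fields on the line.

\begin{lemma}\label{lem:Lie}
Let $\mathfrak h$ be a Lie algebra of real analytic vector fields on $\R$
that contains the constant $1$ and a bounded nonconstant function. Then
either $\mathfrak h=\operatorname{span}\{1,\cos\vartheta x,\sin\vartheta x\}$
for some $\vartheta>0$, or the fields $v^{[k]}$, $v\in\mathfrak h$, span
the tangent space at every point of $\mathcal J^k$, for every $k$.
\end{lemma}

\begin{proof}
The space $\mathfrak h$ is closed under differentiation. If
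$\dim\mathfrak h\le3$, it therefore consists of exponential polynomials.
A bounded nonconstant exponential polynomial is a trigonometric sum with
a nonzero frequency $\vartheta$. Its derivatives span a space containing
$\cos\vartheta x$ and $\sin\vartheta x$, which gives the first
alternative.

Suppose that $\dim\mathfrak h\ge4$, and fix $y_0\in\R$. By analyticity,
the nonzero elements of $\mathfrak h$ have at least four different orders
of vanishing at $y_0$. Differentiation lowers a positive order by one, so
the orders $0,1,2,3$ occur. The bracket of elements of orders $2$ and
$s\ge3$ has order $s+1$. Hence all orders occur, and
$v\mapsto j^k_{y_0}v$ maps $\mathfrak h$ onto $\R^{k+1}$. Finally,
$v^{[k]}(y)$ is a triangular linear function of $j^k_{y_0}v$ with
diagonal entries $1,y_1,\ldots,y_1^k$, all of which are nonzero.
\end{proof}

\subsection{Nonlinear Bernoulli convolutions}

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
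Write $-b_1\le b'\le-b_0<0$. Let $\mu_h$ be the law of the composition of
$\lfloor1/h\rfloor$ independent steps. It has the same stationary measure
as a single step. Let $\mu_0$ be the law of the time-one map $x\mapsto Y_1$
of
\begin{equation}\label{eq:sde}
Y_t=x+\int_0^tb(Y_s)\dd s+W_t,
\end{equation}
where $W$ is a Brownian motion. The stationary density of $\mu_0$ is
proportional to $\exp(2\int_0^xb)$.

For small $h$, all these maps have derivatives between
$\alpha=e^{-2b_1}$ and $\beta=e^{-b_0/2}$. Take $m=m_0(\alpha,\beta,r)$.
Differentiating the recursion and \eqref{eq:sde} in $x$, and using
Gronwall's inequality, bounds the derivatives through order $m$ uniformly
in $h$ and in the noise. Gronwall's inequality also gives
\[
|f(0)|\le C\Bigl(1+\max_{i\le1/h}\sqrt h\,
|\varepsilon_1+\cdots+\varepsilon_i|\Bigr)
\]
under $\mu_h$, and $|f(0)|\le C(1+\max_{t\le1}|W_t|)$ under $\mu_0$.
These maxima have uniformly sub-Gaussian tails, by Hoeffding's maximal
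inequality and the reflection principle. Hence $\mu_h,\mu_0\in\cM$ for a
common $A$. By Donsker's theorem and the Skorokhod representation, the
rescaled random walks can be coupled to converge uniformly to $W$ on
$[0,1]$. Gronwall's inequality then gives locally uniform convergence of
the maps. Thus $\mu_h\to\mu_0$ in $\cM$.

It remains to check nondegeneracy to order $k=m-1$. The jet
$Z_t=j_x^kY_t$ is a non-explosive diffusion on $\mathcal J^k$. It starts
at $(x,1,0,\ldots,0)$ and solves
$\mathrm dZ=b^{[k]}(Z)\dd t+1^{[k]}(Z)\circ\mathrm dW$. Let $\mathfrak h$
be the Lie algebra generated by $1,[b,1],[b,[b,1]],\ldots$. It is
invariant under $[b,\cdot\,]$, and it contains the bounded nonconstant
function $b'$. The first alternative in Lemma~\ref{lem:Lie} is
impossible, because
\[
[b,\cos\vartheta x]=-\vartheta b\sin\vartheta x-b'\cos\vartheta x
\]
is unbounded. So the fields $v^{[k]}$, $v\in\mathfrak h$, span every
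tangent space. This is the parabolic H\"ormander condition. Under it, the
diffusion has a transition density that is jointly smooth in the initial
and terminal points at positive times \cite{Hormander,IK}. By Scheff\'e's
lemma, the density of $Z_1$ is continuous in $x$ in $L^1$. The theorem
now follows from Theorem~\ref{thm:main}(i) and (ii).
\end{proof}

\subsection{Open sets of finite systems}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Choose $0<\alpha<\inf g'$ and $\sup g'<\beta<1$, and put
$m=m_0(\alpha,\beta,r)$. Write $g_e=g+e$. Take $A$ so large that the
bounds in Assumption~\ref{ass:main} hold strictly, with a uniform margin,
for all $g_e$ with $0\le e\le1$. Let $\mu_0$ be the law of $g_\varepsilon$
with $\varepsilon$ uniform on $[0,1]$. We check that $\mu_0$ is
nondegenerate to order $k=m-1$.

Consider the analytic maps
\[
\Theta_t(y,e_1,\ldots,e_t)=j_y^k(g_{e_t}\circ\cdots\circ g_{e_1})
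\in\mathcal J^k .
\]
Choose $t\ge1$ and a point of $\R^{t+1}$ at which the rank of $\Theta_t$
is as large as possible, over all $t$ and all points. The image of a
small neighborhood of this point is a submanifold $\mathcal Y$ whose
dimension is this rank. Varying $e_t$ shows that $1^{[k]}$ is tangent to
$\mathcal Y$. Let $\Phi=g$ or $\Phi=g\circ g$. By maximality of the rank,
varying the last parameter of $\Theta_{t+1}$ or $\Theta_{t+2}$ at zero
produces no new direction. So $1^{[k]}$ is tangent to
$\Phi(\mathcal Y)$, and its pullback $(1/\Phi')^{[k]}$ is tangent to
$\mathcal Y$. Consequently $v^{[k]}$ is tangent to $\mathcal Y$ for every
$v$ in the Lie algebra $\mathfrak h$ generated by $1$, $1/g'$ and
$1/(g\circ g)'$.

The function $1/g'$ is bounded and nonconstant. Suppose that the first
alternative of Lemma~\ref{lem:Lie} holds. Then $g'$ has least period
$P=2\pi/\vartheta$, and $g'\circ g=(g\circ g)'/g'$ has period $P$. We
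have $g(x+P)=g(x)+P'$ for a constant $0<P'<P$, since $0<g'<1$. As $g$ is
onto, $g'$ has period $P'$, a contradiction. Hence $\Theta_t$ has rank
$k+1$ somewhere and, by analyticity, almost everywhere. It therefore
maps absolutely continuous measures to absolutely continuous measures.

By the chain rule,
\[
j_x^kF_{t+1}=R_x\,\Theta_t\bigl(g(x)+\varepsilon_1,\varepsilon_2,\ldots,
\varepsilon_{t+1}\bigr),
\]
where $R_x$ is an invertible linear map depending continuously on $x$.
The argument of $\Theta_t$ has an absolutely continuous law that is
continuous in $x$ in total variation. The same is then true of its image
under $\Theta_t$, and of the image of that under $R_x$. This proves
nondegeneracy.

Let $\cU$ be given by Theorem~\ref{thm:main}. The laws
$N^{-1}\sum_{i=1}^N\delta_{g_{i/N}}$ converge to $\mu_0$, so they belong
to $\cU$ for all large $N$. Fix such an $N$. Using a bounded extension
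operator $C^m(I)\to C^m_b(\R)$, a small perturbation of the maps on $I$
extends to a small perturbation on $\R$. The resulting law, with slightly
perturbed weights, still belongs to the open set $\cU$. The perturbed
maps send $I$ into itself, so their stationary measure is supported in
$I$ and does not depend on the extension. Theorem~\ref{thm:main}(i)
completes the proof.
\end{proof}

\appendix

\section{Sharpness of the hypotheses and conclusions}\label{sec:sharp}

The first assertion of Remark~\ref{rem:sharp} follows from the argument
of Erd\H os \cite{Erdos39}.

\begin{proposition}
Let $\phi=(1+\sqrt5)/2$ and $N\ge1$. The stationary measure $\nu$ of the
maps $x\mapsto x/\phi+i/N$, $1\le i\le N$, with equal weights is not
absolutely continuous.
\end{proposition}

\begin{proof}
Put $D(s)=|N^{-1}\sum_{l=1}^Ne^{2\pi ils}|$. Then
$|\widehat\nu(2\pi N\phi^n)|=\prod_{j=-\infty}^nD(\phi^j)$. The zeros of
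$D$ are non-integer rationals, so no factor vanishes. Moreover,
$\operatorname{dist}(\phi^j,\mathbb Z)\le\phi^{-|j|}$, so
$\sum_j(1-D(\phi^j))<\infty$. The product has a positive limit as
$n\to\infty$, and the Riemann--Lebesgue lemma excludes a density.
\end{proof}

\begin{proposition}
Consider finitely many increasing contractions with Lipschitz constants
at most $\beta<1$ and weights at least $p>0$. If the stationary measure
$\nu$ has a $C^r$ density, then $p\le\beta^{r+1}$.
\end{proposition}

\begin{proof}
The right endpoint $x_*$ of the support is fixed by one of the maps.
Applying this map $n$ times gives $\nu([x_*-C\beta^n,x_*])\ge p^n$. A
$C^r$ density vanishes to the right of $x_*$, so by Taylor's theorem the
same interval has mass at most $C\beta^{(r+1)n}$. Let $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ARW} A.~Algom, F.~Rodriguez Hertz, Z.~Wang, Polynomial Fourier
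decay and a cocycle version of Dolgopyat's method for self conformal
measures, arXiv:2306.01275.

\bibitem{AGT} A.~Avila, S.~Gou\"ezel, M.~Tsujii, Smoothness of solenoidal
attractors, \emph{Discrete Contin. Dyn. Syst.} 15 (2006).

\bibitem{BS} S.~Baker, T.~Sahlsten, Spectral gaps and Fourier dimension
for self-conformal measures with overlaps, arXiv:2306.01389.

\bibitem{BSSS} B.~B\'ar\'any, K.~Simon, B.~Solomyak, A.~\'Spiewak,
Typical absolute continuity for classes of dynamically defined measures,
\emph{Adv. Math.} 399 (2022).

\bibitem{BZ} T.~B\'enard, Z.~Zhang, Rigidity and equidistribution of
random walks by diffeomorphisms near the conservative regime,
arXiv:2605.27008.

\bibitem{BQ} Y.~Benoist, J.-F.~Quint, On the regularity of stationary
measures, \emph{Israel J. Math.} 226 (2018).

\bibitem{BP} E.~Bombieri, J.~Pila, The number of integral points on arcs
and ovals, \emph{Duke Math. J.} 59 (1989).

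\bibitem{Bourgain12} J.~Bourgain, Finitely supported measures on
$SL_2(\R)$ which are absolutely continuous at infinity, in
\emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math.
2050, Springer, 2012.

\bibitem{BDG} J.~Bourgain, C.~Demeter, L.~Guth, Proof of the main
conjecture in Vinogradov's mean value theorem for degrees higher than
three, \emph{Ann. of Math.} 184 (2016).

\bibitem{CGY} M.~Chen, S.~Guo, T.~Yang, A multi-parameter cinematic
curvature, arXiv:2306.01606.

\bibitem{Erdos39} P.~Erd\H os, On a family of symmetric Bernoulli
convolutions, \emph{Amer. J. Math.} 61 (1939).

\bibitem{Erdos40} P.~Erd\H os, On the smoothness properties of a family
of Bernoulli convolutions, \emph{Amer. J. Math.} 62 (1940).

\bibitem{GGW} S.~Gan, S.~Guo, H.~Wang, A restricted projection problem
for fractal sets in $\R^n$, arXiv:2211.09508.

\bibitem{GLYZ} S.~Guo, Z.~K.~Li, P.-L.~Yung, P.~Zorin-Kranich, A short
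proof of $\ell^2$ decoupling for the moment curve, \emph{Amer. J. Math.}
143 (2021).

\bibitem{Hormander} L.~H\"ormander, Hypoelliptic second order
differential equations, \emph{Acta Math.} 119 (1967).

\bibitem{IK} K.~Ichihara, H.~Kunita, A classification of the second order
degenerate elliptic operators and its probabilistic characterization,
\emph{Z. Wahrsch. Verw. Gebiete} 30 (1974).

\bibitem{JS} B.~Jakubczyk, E.~D.~Sontag, Controllability of nonlinear
discrete-time systems: a Lie-algebraic approach, \emph{SIAM J. Control
Optim.} 28 (1990).

\bibitem{KK1} S.~Kittle, C.~Kogler, On absolute continuity of
inhomogeneous and contracting on average self-similar measures,
arXiv:2409.18936.

\bibitem{KK2} S.~Kittle, C.~Kogler, On $L^p$ density of self-similar
measures and Bernoulli convolutions, arXiv:2611.17277.

\bibitem{LV} E.~Lindenstrauss, P.~P.~Varj\'u, Random walks in the group
of Euclidean isometries and self-similar measures, \emph{Duke Math. J.}
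165 (2016).

\bibitem{OpenAI} OpenAI, Arithmetic classification and non-Pisot
singularity for Bernoulli convolutions, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem{PS} M.~Pramanik, A.~Seeger, $L^p$ regularity of averages over
curves and bounds for associated maximal operators, \emph{Amer. J. Math.}
129 (2007).

\bibitem{Sahlsten} T.~Sahlsten, Fourier transforms and iterated function
systems, arXiv:2311.00585.

\bibitem{Shmerkin} P.~Shmerkin, On the exceptional set for absolute
continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24
(2014).

\bibitem{Solomyak} B.~Solomyak, On the random series $\sum\pm\lambda^n$
(an Erd\H os problem), \emph{Ann. of Math.} 142 (1995).

\bibitem{Sun} L.~Sun, Regularization and full support for the CBO
equation with measure initial data, arXiv preprint, October 2026.

\bibitem{Varju} P.~P.~Varj\'u, Absolute continuity of Bernoulli
convolutions for algebraic parameters, \emph{J. Amer. Math. Soc.} 32
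(2019).

\end{thebibliography}

\end{document}
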